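\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[text={15.5cm,23cm},centering]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dlog}{\mathrm{d}\log}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ISO}{ISO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

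\begin{document}

\begin{center}
{\huge Gauge fixing and the absence of cluster\\[.2em] coordinates on closed surfaces}

\vspace{1.5em}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Moduli spaces of flat connections on punctured surfaces carry cluster
coordinates. We show that those on closed surfaces do not. For every complex
semisimple group and every genus $g\geq2$, the identity component of the
character variety contains no open algebraic torus. The proof fixes the gauge by
means of one handle. The Dirac bracket of the resulting dynamical variables shows
that a torus chart would allow a rational gauge fixing at its corners, and this is
excluded by Galois cohomology. For several series of groups, including $\SL_2$ in
genus $g\geq3$, we also exclude all rational coordinates in which the Goldman
bracket is polynomial. It follows that the Kauffman bracket skein algebra of a
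closed surface of genus $g\geq3$ is not birational to a quantum torus.
\end{abstract}

\section{Introduction}

Moduli spaces of flat connections on surfaces are the phase spaces of
Chern-Simons theory and the central objects of higher Teichm\"uller theory. If the
surface has punctures, they can be described by cluster coordinates
\cite{FG,GSV,GS}. These define open algebraic tori in the moduli space of framed
connections, on which the Goldman bracket is log-canonical and all traces of
holonomies are Laurent polynomials. Much of what is known about positivity,
canonical bases and quantisation rests on such charts. Their quantum counterparts
realise skein algebras inside quantum tori and quantum cluster algebras
\cite{BW1,Mu}.

The construction starts from an ideal triangulation and does not apply to closed
surfaces. Whether the moduli space of a closed surface has cluster coordinates of
some other origin is a natural and long-standing question. The known results are
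constructions that come close. Coordinates of Fenchel-Nielsen type \cite{SWZ}
require a choice of eigenvectors along a pants decomposition and thus live on a
finite cover. In the same spirit, Detcherry and Santharoubane \cite{DS} embed the
skein algebra of a closed surface into a localised quantum torus. Chekhov and
Shapiro \cite{CS} obtained a cluster description of the Teichm\"uller space in
genus two and proposed an extension to higher genus. We know of no earlier result
that obstructs cluster coordinates in any genus.

In this article we answer the question in the negative. Our argument has a parallel in the
gauge fixing procedure of Meusburger and Sch\"onfeld \cite{MS}. They impose gauge
conditions on two holonomies and find that the Dirac bracket is governed by
commuting dynamical variables, whose flows lie in a Cartan subalgebra. They also
observe that the conjugacy class of this subalgebra changes with the dynamical
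variables, so that a standard gauge can only be reached locally. Both facts
have analogues here, and we turn the failure of a global standard gauge into
an obstruction to coordinates.

Let $X$ be the identity component of the $G$-character variety of a closed
oriented surface of genus $g\geq2$, where $G$ is complex semisimple. We speak of
the \emph{borderline case} if $g=2$ and $G$ has a simple factor of type $A_1$. Our
first main result is the following.

\begin{theorem*}
Let $\varphi:T\to X$ be a dominant morphism from an algebraic torus of dimension
$\dim X$. In the borderline case, assume that $\varphi$ contracts no divisor. Then
$\varphi$ is not birational. If $G$ is of type $A_{n-1}$, its degree is divisible
by $n$. In particular, $X$ never contains an open torus, and $\CC[X]$ is never a
cluster algebra.
\end{theorem*}

No compatibility between $\varphi$ and the Goldman bracket is assumed. One could
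still hope for log-canonical coordinates in which the traces are only rational
functions. Our second main result excludes this for several series of groups.

\begin{theorem*}
Let $G$ be simple of type $B_r$, $G_2$, $F_4$, $E_8$, or $A_{n-1}$ with $n$ a prime
power, and exclude the borderline case. Then $\CC(X)$ has no system of
algebraically independent generators whose Goldman brackets are polynomials. For
$g\geq3$, the skew field of fractions of the Kauffman bracket skein algebra is not
that of a quantum torus.
\end{theorem*}

The second theorem solves, for these spaces, the Gelfand-Kirillov problem in its
quantum form and in the Poisson form of \cite{GL}. We have not been able to prove
it for the remaining simple groups.

Several ideas in the proofs have precedents. Obstructions from unramified
cohomology go back to \cite{AM,CTO}, and the Brauer class that obstructs a
universal bundle is studied for moduli of vector bundles in \cite{BBGN}. Generic
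division algebras were used against the Gelfand-Kirillov conjecture in \cite{AOV},
and the passage from skew fields to the centres of their specialisations follows
\cite{Pre}. Valuations enter the study of character varieties in \cite{MoS}, of
Poisson fields in \cite{HTWZ} and of volume forms in \cite{CKT}. The relation
between the Goldman form and $K_2$ is known \cite{FG}. What is new here is the
use of the Dirac bracket to split the gauge torsor at the corners of a torus, and
the conclusions drawn from it.

Section \ref{sec:notation} fixes the notation and lists the results we quote.
Section \ref{sec:background} explains the geometric background and is not needed
for the proofs. In Section \ref{sec:charts} we compute the Dirac bracket and prove
the first theorem. Section \ref{sec:birational} treats birational changes of
coordinates and skein algebras. Section \ref{sec:outlook} collects the cases that
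remain open.

\section{Notations and conventions}
\label{sec:notation}

All fields contain $\CC$. We denote by $G$ a non-trivial connected semisimple
group over $\CC$, by $\tilde G$ its simply connected cover and by $\bar G$ its
adjoint group. We fix a maximal torus $H\subset G$ with image $\bar H\subset\bar G$,
root vectors $e_\theta$ and the Killing form $\langle\,,\rangle$. The element of
$\operatorname{Lie}H$ dual to a root $\theta$ is $\theta^\sharp$, and
$(\theta,\theta')=\theta'(\theta^\sharp)$.

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with fundamental group
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]=1\rangle .
\]
Let $R$ be the image of $\Hom(\pi,\tilde G)$ in $\Hom(\pi,G)$. It is the connected
component of the trivial representation, and it is irreducible \cite{Li}. We set
$X=R/\!\!/G$, $N=\dim X=(2g-2)\dim G$ and $K=\CC(X)$. A representation is
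\emph{good} if its orbit is closed and its stabiliser is the centre of $G$. The
good representations form a principal $\bar G$-bundle $\cP$ over a smooth dense
open subset $X^\circ\subset X$ \cite{Si}. For an extension $F$ of $K$, we write
$\cP_F$ for the resulting $\bar G$-torsor over $F$.

Choose a representation $\rho\in\cP_K(\bar K)$, where $\bar K$ is an algebraic
closure of $K$. A derivation $\partial$ of $\bar K$ over $\CC$ defines the cocycle
$u_\partial(\gamma)=\partial\rho(\gamma)\,\rho(\gamma)^{-1}$, and the Goldman form
\cite{Go1} is
\begin{equation}\label{eq:goldman}
\omega(\partial,\partial')=\langle u_\partial\cup u_{\partial'}\rangle\,[\Sigma].
\end{equation}
It is symplectic on $X^\circ$. We denote its Poisson bracket by $\{\,,\}$ and set
$\Omega=\omega^{N/2}$. The bracket extends uniquely to $\bar K$. We use the
following results.
\begin{itemize}
\item[(X1)] Let $f$ be a class function on $G$, with gradient
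$\nabla f:G\to\operatorname{Lie}G$. The Hamiltonian flow of $f(\rho(a_1))$ replaces
$\rho(b_1)$ by $\rho(b_1)\exp\bigl(s\nabla f(\rho(a_1))\bigr)$ and fixes the other
generators \cite{Go2}. We choose the sign of the bracket accordingly.
\item[(X2)] $X$ has symplectic singularities: it is normal, and $\omega$ extends to
a regular form on a resolution. This is proved in \cite{BS} for type $A$ and in
\cite{Sh} for all $G$. If moreover the singular locus has codimension at least
four, then $X$ is terminal \cite{Na}. This means that $\ord_v\Omega>0$ for every
divisorial valuation $v$ whose centre on $X$ has codimension at least two.
\end{itemize}

We write $H^d(F)=H^d(F,\ZZ/m)$ for Galois cohomology and $(f)\in H^1(F)$ for the
class of $f\in F^\times$. An \emph{invariant} of $\bar G$ assigns to each
$\bar G$-torsor $P$ over each field $F$ a class $\iota(P)\in H^d(F)$, for fixed $m$
and $d>0$, compatibly with field extensions. It then vanishes on trivial torsors.
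The following facts can be found in \cite{GMS} and \cite[\S31]{KMRT}.
\begin{itemize}
\item[(I1)] If $P$ is a torsor over a discrete valuation ring containing $\CC$,
then the invariant of its generic fibre has residue zero.
\item[(I2)] If $P$ is a torsor over a regular local ring containing $\CC$, and
$\iota$ vanishes on its generic fibre, then $\iota$ vanishes on its closed fibre.
\item[(I3)] A class in $H^d(F(x))$ whose residues vanish at all closed points of
the affine line over $F$ comes from $H^d(F)$.
\item[(I4)] Every $\bar G$ has a non-zero invariant. If $\bar G$ is not simply
connected, a Tits algebra provides one of degree two. For $\PGL_n$ this is the
Brauer class, which has order $n$. For $G_2$, $F_4$ and $E_8$ there is the Rost
invariant, of degree three and of order $2$, $6$ and $60$, respectively.
\end{itemize}

Finally, let $T$ be a torus with coordinates $x_1,\dots,x_N$. Its \emph{corner
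field} is $\FF=\CC((x_1))\cdots((x_N))\supset\CC(T)$. The algebraic closure
$\bar\FF$ is the union of the fields $\CC((x_1^{1/k}))\cdots((x_N^{1/k}))$. The
lowest exponent of a series, in the lexicographic order, defines a Galois invariant
valuation $\val:\bar\FF^\times\to\QQ^N$. The derivations
$D_i=x_i\,\partial/\partial x_i$ multiply each monomial by a scalar and annihilate
the constants. Hence
\begin{equation}\label{eq:val}
\val(D_if)\geq\val(f),\qquad\text{with strict inequality if }\val(f)=0.
\end{equation}

\section{Background and motivation}
\label{sec:background}

\subsection{Gauge fixing and dynamical variables}

The moduli space arises from a space of holonomies by imposing the relation of
$\pi$ as a constraint and dividing by conjugation \cite{FR}. Gauge fixing replaces
the quotient by a slice, and the Poisson structure by the Dirac bracket. For the
group $\ISO(2,1)$ and gauge conditions on two holonomies, it is shown in \cite{MS}
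that this bracket is described by a classical dynamical $r$-matrix; see \cite{Xu}
for other groups. The dynamical variables are the conjugation invariants of the
product of the two holonomies. They commute with each other and generate flows
along the Cartan subalgebra that centralises this product. Where the product
passes from elliptic to hyperbolic, the Cartan subalgebra changes its conjugacy
class, and the transformation to a standard gauge breaks down.

\subsection{Rational gauge fixing}

This phenomenon has an algebraic counterpart. A gauge fixing by rational functions
is a rational section of $\cP\to X^\circ$, that is, a trivialisation of $\cP_K$.
The standard gauge condition $\rho(a_1)\in H$ can be solved only after adjoining
the eigenvalues of $\rho(a_1)$ to $K$. Over $K$ itself, the centraliser of this
holonomy is a non-split torus. Non-split tori thus take the place of the elliptic
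Cartan subalgebras in \cite{MS}, and split tori that of the hyperbolic ones. Over
any extension of $K$ that splits the centraliser, the gauge can be fixed
completely.

\subsection{Cluster coordinates}

On a punctured surface, the framing used in \cite{FG} singles out a Borel subgroup
at each puncture. It reduces the gauge torsor to a solvable group and thereby
trivialises it. On a closed surface there is no framing, and we will see that the
torsor is non-trivial. The task is to show that a torus chart would nevertheless
make all its invariants vanish. The reason is that the dynamical variables
generate periodic flows. This is impossible for a function that stays finite and
non-zero at a corner of a log-canonical torus. All eigenvalue ratios must
therefore tend to zero or infinity at the corner, so that the holonomy is
hyperbolic there.

\section{Gauge fixing and torus charts}
\label{sec:charts}

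\subsection{The gauge torsor and the Dirac bracket}

We first estimate the set on which the gauge group fails to act freely. The count
is standard, but it explains the borderline case.

\begin{lemma}\label{lem:codim}
The codimension of $X\setminus X^\circ$ is at least two. Outside the borderline
case it is at least four, and $X$ is terminal.
\end{lemma}

\begin{proof}
Represent a point of $X\setminus X^\circ$ by a representation with closed orbit.
The Zariski closure $L$ of its image is reductive and centralises a non-central
semisimple element of $G$. Set $c=\dim G-\dim L$ and
$z=\dim(\operatorname{Lie}L)^L$. At least two roots are non-trivial on that
element, so $c\geq2$, and equality requires a factor of type $A_1$. Moreover,
$\operatorname{Lie}L$ lies in a Levi subalgebra with a centre of dimension at
least $z$, so $c\geq2z$.

The representations with dense image in $L$ map to a subset of $X$ of dimension at
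most $\dim H^1(\pi,\operatorname{Lie}L)=(2g-2)\dim L+2z$. As there are only
countably many conjugacy classes of reductive subgroups, the codimension of
$X\setminus X^\circ$ is bounded below by the minimum of the even numbers
$(2g-2)c-2z\geq(2g-3)c$. These are at least two, and at least four unless
$g=c=2$. The last claim follows from (X2).
\end{proof}

The next lemma shows that there is no rational gauge fixing, in a form that is
visible in cohomology. It is a versality argument in the manner of \cite{DR}, based
on the $\bar G$-equivariant map
\begin{equation}\label{eq:double}
G\times G\to R,\qquad(A,B)\mapsto(A,B,B,A,1,\dots,1).
\end{equation}

\begin{lemma}\label{lem:versal}
If $\iota$ is a non-zero invariant of $\bar G$, then $\iota(\cP_K)\neq0$.
\end{lemma}

\begin{proof}
A general pair $(A,B)$ generates a Zariski dense subgroup, so \eqref{eq:double}
maps a dense invariant open set $U\subset G\times G$ into $\cP$. Let $P$ be a
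$\bar G$-torsor over a field $F$. The twist of $G\times G$ by $P$ is a connected
linear algebraic group over $F$, and its $F$-points are therefore dense. Hence the
twist of $U$ has an $F$-point, which is an equivariant map $P\to U$. It follows
that $P$ is the fibre of $\cP$ at an $F$-point of $X^\circ$. If $\iota(\cP_K)=0$,
then (I2), applied to the local ring of $X^\circ$ at the image of this point, gives
$\iota(P)=0$. As $P$ was arbitrary, $\iota=0$.
\end{proof}

By \eqref{eq:double}, the map $\rho\mapsto(\rho(a_1),\rho(b_1))$ from $R$ to
$G\times G$ is surjective. Over $\bar K$ we can therefore choose
$\rho\in\cP_K(\bar K)$ subject to the gauge condition
\begin{equation}\label{eq:gauge}
A:=\rho(a_1)\in H(\bar K),
\end{equation}
and we do so from now on. Set $B=\rho(b_1)$. For each root $\theta$, we define the
\emph{dynamical variable} $\lambda_\theta=\theta(A)$ and the \emph{twist variable}
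$\tau_\theta$, the coefficient of $e_\theta$ in $\Ad(B)e_\theta$. Both are
invariant under the residual gauge group $\bar H$. Since the pair $(A,B)$ is
generic, we have $\lambda_\theta\neq1$ and $\tau_\theta\neq0$. The Dirac bracket
for \eqref{eq:gauge} is the extension of the Goldman bracket to these algebraic
functions. We need only its part that involves the dynamical variables.

\begin{lemma}\label{lem:dirac}
For all roots $\theta,\theta'$,
\[
\{\lambda_\theta,\lambda_{\theta'}\}=0,\qquad
\{\lambda_\theta,\tau_{\theta'}\}=(\theta,\theta')\,\lambda_\theta\,\tau_{\theta'} .
\]
\end{lemma}

\begin{proof}
Near a general point of $H$, the quotient map $H\to G/\!\!/G$ is a local analytic
isomorphism. A branch of $\log\theta$ is thus locally an analytic function of
class functions, and its gradient at $A$ is $\theta^\sharp$. By (X1) and the chain
rule, the flow of $\log\lambda_\theta$ is
$(A,B)\mapsto(A,B\exp(s\theta^\sharp))$. It preserves the gauge condition, fixes
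$\lambda_{\theta'}$ and multiplies $\tau_{\theta'}$ by $e^{s(\theta,\theta')}$.
\end{proof}

\subsection{Torus charts are log-canonical}

\begin{definition}\label{def:chart}
A \textbf{torus chart} is a dominant morphism $\varphi:T\to X$ from an algebraic
torus of dimension $N$. In the borderline case we require that $\varphi$ contracts
no divisor. Its \textbf{degree} is $[\CC(T):K]$.
\end{definition}

To apply Lemma \ref{lem:dirac} on a torus chart, we need to know the Goldman form
in the coordinates of $T$. We include a short proof that it comes from $K_2$.

\begin{lemma}\label{lem:k2}
Over $\bar K$, the form $\omega$ is a finite $\CC$-linear combination of forms
$\dlog f\wedge\dlog f'$ with $f,f'\in\bar K^\times$.
\end{lemma}

\begin{proof}
Lift $\rho$ to a homomorphism $\pi\to\tilde G(\bar K)$. For derivations
$\partial,\partial'$ of $\bar K$, the formula
\[
c(y,y')=\langle y^{-1}\partial y,\ \partial'y'\,y'^{-1}\rangle
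\]
defines a $2$-cocycle on the abstract group $\tilde G(\bar K)$, because it is the
cup product of two $1$-cocycles. By \eqref{eq:goldman},
$\omega(\partial,\partial')$ is the value of $c$ on
$\rho_*[\Sigma]\in H_2(\tilde G(\bar K),\ZZ)$.

This homology group is the kernel of the universal central extension. It is
generated by the Steinberg symbols $c_\theta(f,f')$, and $c_\theta(f,f'^2)$ is the
commutator of lifts of $h=\theta^\vee(f)$ and $h'=\theta^\vee(f')$
\cite[\S\S6,7]{St}. Every element of $\bar K$ is a square, so the group is
generated by the classes of the cycles $(h|h')-(h'|h)$. On such a cycle, $c$ takes
the value
$\langle\theta^\vee,\theta^\vee\rangle\,(\dlog f\wedge\dlog f')(\partial,\partial')$.
The expansion of $\rho_*[\Sigma]$ in these generators does not depend on
$\partial,\partial'$, which proves the claim.
\end{proof}

For a torus chart, we extend the inclusion $K\subset\CC(T)\subset\FF$ to an
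embedding $\bar K\subset\bar\FF$. The derivations $D_i$ preserve $\bar K$.

\begin{lemma}\label{lem:logcan}
Let $\varphi:T\to X$ be a torus chart. Then $\varphi^{-1}(X\setminus X^\circ)$
contains no divisor, and there are constants $c_{ij}\in\CC$ such that
\begin{equation}\label{eq:logcan}
\{f,f'\}=\sum_{i,j}c_{ij}\,D_if\,D_jf'\qquad\forall f,f'\in\bar K .
\end{equation}
\end{lemma}

\begin{proof} $\quad$
\begin{enumerate}
\item We show that $\varphi^*\omega$ is regular on $T$. If $\varphi$ contracts no
divisor, then $\varphi^{-1}(X\setminus X^\circ)$ contains no divisor by Lemma
\ref{lem:codim}, and the claim follows. In general, $\varphi$ lifts to a resolution
of $X$ outside a set of codimension two, and the claim follows from (X2).

\item The coefficients $\omega(D_i,D_j)$ are therefore Laurent polynomials. By Lemma
\ref{lem:k2} and \eqref{eq:val}, they have non-negative valuation. The same
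argument applies to the coordinates $x_1^{-1},\dots,x_N^{-1}$. Every exponent that
occurs is thus both non-negative and non-positive in the lexicographic order, so
the coefficients are constant. As $\varphi$ is dominant, they form an invertible
matrix. This proves \eqref{eq:logcan} and shows that $\varphi^*\Omega$ vanishes
nowhere on $T$.

\item Suppose that a prime divisor $E\subset T$ maps into $X\setminus X^\circ$. Then
$E$ is contracted, so we are not in the borderline case, and $X$ is terminal. The
restriction of $\ord_E$ to $K$ is a multiple $e\cdot v$ of a divisorial valuation
with $\ord_v\Omega>0$. Hence
$\ord_E\varphi^*\Omega=e(\ord_v\Omega+1)-1>0$, contrary to step 2.\qedhere
\end{enumerate}
\end{proof}

\subsection{The obstruction}

We now compare the two descriptions of the bracket. The result is that the gauge
can be fixed without any extension at the corner of a chart.

\begin{lemma}\label{lem:corner}
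For every torus chart, the torsor $\cP_\FF$ is trivial.
\end{lemma}

\begin{proof} $\quad$
\begin{enumerate}
\item Lemma \ref{lem:dirac} and \eqref{eq:logcan} give, for every root $\theta$,
\[
(\theta,\theta)=\sum_{i,j}c_{ij}\,\frac{D_i\lambda_\theta}{\lambda_\theta}\,
\frac{D_j\tau_\theta}{\tau_\theta}.
\]
If $\val(\lambda_\theta)=0$, then by \eqref{eq:val} the right-hand side has
positive valuation, whereas the left-hand side is a non-zero constant. Hence
$\val(\lambda_\theta)\neq0$ for all roots. As $\theta\mapsto\val(\lambda_\theta)$
is additive, the set $\Phi_+=\{\theta\mid\val(\lambda_\theta)>0\}$ is a system of
positive roots.

\item For $\sigma\in\Gal(\bar\FF/\FF)$, there is a unique
$n_\sigma\in\bar G(\bar\FF)$ with $\sigma(\rho)=n_\sigma\rho\,n_\sigma^{-1}$, and
these elements define the class of $\cP_\FF$. Both $A$ and $\sigma(A)$ are regular
elements of $H$, so $n_\sigma$ normalises $H$. Let $w_\sigma$ be its image in the
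Weyl group. Then
\[
\sigma(\lambda_\theta)=\theta(n_\sigma An_\sigma^{-1})=\lambda_{w_\sigma^{-1}\theta}.
\]
The valuation is Galois invariant, so $w_\sigma$ preserves $\Phi_+$ and is
trivial.

\item The cocycle thus takes its values in the split torus $\bar H$. It is a
coboundary by Hilbert's Theorem 90.\qedhere
\end{enumerate}
\end{proof}

To propagate this information from the corner to the whole chart, we use the
following well-known description of the unramified cohomology of a torus.

\begin{lemma}\label{lem:unram}
Let $d>0$, and let $\eta\in H^d(\CC(T))$ have residue zero along every prime
divisor of $T$. If $\eta$ vanishes in $H^d(\FF)$, or if its residues along the
hyperplanes $x_i=0$ vanish, then $\eta=0$.
\end{lemma}

\begin{proof}
We claim that $\eta$ is a $\ZZ/m$-linear combination of the classes
$(x_{i_1})\cup\dots\cup(x_{i_d})$ with $i_1<\dots<i_d$. Let
$F=\CC(x_1,\dots,x_{N-1})$, and let $\eta_1\in H^{d-1}(F)$ be the residue of $\eta$
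at $x_N=0$. By (I3), we have $\eta=\eta_0+(x_N)\cup\eta_1$ with $\eta_0\in H^d(F)$.
For a prime divisor $E$ of the torus in the first $N-1$ variables, the residue of
$\eta$ along $E\times\CC^\times$ is
$\partial_E\eta_0\pm(x_N)\cup\partial_E\eta_1$. Its vanishing implies that both
$\partial_E\eta_1$ and $\partial_E\eta_0$ vanish. The claim follows by induction on
$N$. Each coefficient of the linear combination is an iterated residue along
coordinate hyperplanes, and these residues can be computed in $\FF$.
\end{proof}

\begin{theorem}\label{thm:charts}
The degree of a torus chart is divisible by the order of every invariant of
$\bar G$. In particular, it is greater than one, and it is divisible by $n$ if $G$
is of type $A_{n-1}$.
\end{theorem}

\begin{proof}
Let $\iota$ be an invariant, $\delta$ the degree of the chart and
$\eta=\iota(\cP_{\CC(T)})$. By Lemma \ref{lem:logcan}, the pull-back of $\cP$ is a
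torsor over the local ring of every prime divisor of $T$. By (I1), all residues of
$\eta$ on $T$ vanish. By Lemma \ref{lem:corner}, $\eta$ vanishes in $H^d(\FF)$, and
Lemma \ref{lem:unram} gives $\eta=0$. Corestriction from $\CC(T)$ to $K$ yields
$\delta\cdot\iota(\cP_K)=0$. Lemma \ref{lem:versal}, applied to $\delta\cdot\iota$,
shows that $\delta\cdot\iota=0$. The remaining statements follow from (I4).
\end{proof}

\begin{corollary}\label{cor:cluster}
For all $G$ and all $g\geq2$, the variety $X$ contains no open algebraic torus,
and $\CC[X]$ is neither a cluster algebra nor an upper cluster algebra. Outside the
borderline case, there are no algebraically independent generators
$x_1,\dots,x_N$ of $K$ with $\CC[X]\subset\CC[x_1^{\pm1},\dots,x_N^{\pm1}]$.
\end{corollary}

\begin{proof}
An open torus is a torus chart of degree one. In a cluster algebra or an upper
cluster algebra, inverting the variables of one seed produces a Laurent polynomial
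ring and hence an open torus. Generators as in the last statement define a
birational morphism $T\to X$, which is again a torus chart of degree one.
\end{proof}

The last statement excludes cluster Poisson structures in the sense of \cite{FG},
and any other structure with a Laurent phenomenon. Note that the statements about
open tori and cluster algebras do not depend on (X2), because an open immersion
contracts no divisor.

For $G=\SL_2$ the argument is explicit. The holonomies span a quaternion algebra
over $K$ with Hilbert symbol
\[
\bigl(\tr^2\!A-4,\ \tr(ABA^{-1}B^{-1})-2\bigr),
\]
see \cite[\S3.6]{MR}. Over the reals, the sign of the first entry decides whether
$A$ is elliptic or hyperbolic. Lemma \ref{lem:corner} shows that this entry is a
square at the corner of any torus chart, and Theorem \ref{thm:charts} concludes
that the algebra splits on the entire chart. Every torus chart must therefore
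have even degree.

\section{Birational transformations and skein algebras}
\label{sec:birational}

\subsection{Rational coordinates}

A birational map from an affine space to $X$ may send divisors to infinity, where
$\cP$ is not defined. We can control these divisors whenever the group has an
invariant that detects anisotropy. Call a torsor \emph{isotropic} if the
corresponding twisted form of $\bar G$ has a proper parabolic subgroup over the
ground field. The torsor then reduces to a proper Levi subgroup of $\bar G$.

\begin{lemma}\label{lem:beta}
Let $G$ be simple of type $B_r$, $G_2$, $F_4$, $E_8$, or $A_{n-1}$ with $n$ a power
of a prime $p$. Then $\bar G$ has a non-zero invariant $\beta$ that vanishes on all
isotropic torsors.
\end{lemma}

\begin{proof} $\quad$
\begin{enumerate}
\item In type $A_{n-1}$, let $\beta$ be $n/p$ times the Brauer class. The algebra of
an isotropic torsor is not a division algebra, so its index divides $n/p$.

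\item In type $B_r$, torsors are quadratic forms of dimension $2r+1$ and determinant
one. Let $\beta$ be the Stiefel-Whitney class $w_{2r}$, which is non-zero
\cite{GMS}. As $-1$ is a square, an isotropic form is the sum of
$\langle1,1\rangle$ and a form of dimension $2r-1$, so that $w_{2r}$ vanishes.

\item In types $G_2$, $F_4$ and $E_8$, let $p$ be $2$, $3$ and $5$, respectively, and
let $\beta$ be the $p$-primary part of the Rost invariant. A torsor under a proper
Levi subgroup reduces to its derived group, which is simply connected. For $G_2$
it is therefore trivial. For $F_4$ it splits over an extension of degree $2^a$, and
for $E_8$ over one of degree $2^a3^b$ \cite{Ti}. By corestriction, $\beta$ vanishes
on it.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{lem:infinity}
Let $v$ be a divisorial valuation of $K$ that has no centre on $X$, and let $K_v$
be the completion. Then $\cP_{K_v}$ is isotropic.
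\end{lemma}

\begin{proof}
The ring $\CC[X]$ is integral over the subring generated by the functions
$\tr\Ad\rho(\gamma)$, $\gamma\in\pi$ \cite{Vi,Pr}. Hence one of these has negative
valuation. The holonomy of $\gamma$ is a $K_v$-point of the twisted form of $G$,
and it has an eigenvalue of negative valuation on the twisted Lie algebra. The sum
of the generalised eigenspaces whose eigenvalues have non-negative valuation is a
proper parabolic subalgebra. It is Galois stable and hence defined over $K_v$.
\end{proof}

\begin{theorem}\label{thm:birational}
Let $G$ be as in Lemma \ref{lem:beta}, and exclude the borderline case. Then there
are no algebraically independent generators $x_1,\dots,x_N$ of $K$ such that
\begin{equation}\label{eq:volume}
\Omega=\frac{\mathrm dx_1\wedge\dots\wedge\mathrm dx_N}{f}\qquad
\text{with }f\in\CC[x_1,\dots,x_N].
\end{equation}
In particular, there are none for which all brackets $\{x_i,x_j\}$ are
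polynomials. This excludes rational log-canonical coordinates and rational Darboux
coordinates.
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:volume} holds, and set $\eta=\beta(\cP_K)$. Let $v$ be the
valuation of a prime divisor of the affine space with coordinates
$x_1,\dots,x_N$. Then $\ord_v\Omega\leq0$.
\begin{enumerate}
\item If $v$ has a centre on $X$, this centre is a prime divisor, because $X$ is
terminal. By Lemma \ref{lem:codim}, its generic point lies in $X^\circ$. The
residue of $\eta$ at $v$ vanishes by (I1).

\item If $v$ has no centre on $X$, then $\eta$ vanishes over $K_v$ by Lemmas
\ref{lem:beta} and \ref{lem:infinity}. Its residue vanishes again.
\end{enumerate}
Lemma \ref{lem:unram} now gives $\eta=0$, which contradicts Lemma
\ref{lem:versal}. If the brackets $\{x_i,x_j\}$ are polynomials, then
\eqref{eq:volume} holds with $f$ a constant multiple of their Pfaffian.
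\end{proof}

\subsection{Skein algebras}

Let $G=\SL_2$, and let $\cS$ be the Kauffman bracket skein algebra of $\Sigma$ over
$\CC[q^{\pm1}]$. We take the variable of the Kauffman bracket to be $q^e$ for a
fixed integer $e\geq1$, which allows for the roots used in quantum traces. For
$\xi\in\CC^\times$, set $\cS_\xi=\cS/(q-\xi)$. The centre $Z_\xi$ of $\cS_\xi$
carries the Poisson bracket
\begin{equation}\label{eq:defbracket}
\{z,z'\}_\xi=\frac{\tilde z\tilde z'-\tilde z'\tilde z}{q-\xi}\ \bmod(q-\xi),
\end{equation}
where the tilde denotes any lift to $\cS$. We use the following results.
\begin{itemize}
\item[(S1)] $\cS$ is finitely generated as an algebra and free over
$\CC[q^{\pm1}]$, and $\cS$ and all $\cS_\xi$ are Noetherian domains \cite{PS}.
\item[(S2)] If $\xi^e$ has order $2\ell$ with $\ell\geq3$ odd, then $\cS_\xi$ is a
finite module over $Z_\xi$, and the Chebyshev homomorphism is an isomorphism
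$\CC[X]\to Z_\xi$ \cite{BW2,FKL}. It identifies \eqref{eq:defbracket} with a
non-zero multiple of the Goldman bracket \cite{GJS}.
\end{itemize}
A \emph{quantum torus} $\cQ$ is a $\CC[q^{\pm1}]$-algebra with generators
$x_1^{\pm1},\dots,x_M^{\pm1}$ and relations $x_ix_j=q^{m_{ij}}x_jx_i$, for an
antisymmetric integer matrix $(m_{ij})$.

\begin{theorem}\label{thm:skein}
For $g\geq3$, there is no quantum torus $\cQ$ such that $\Frac\cS$ and $\Frac\cQ$
are isomorphic as $\CC(q)$-algebras. In particular, $\cS$ is not a quantum cluster
algebra.
\end{theorem}

\begin{proof}
Suppose that $\psi:\Frac\cS\to\Frac\cQ$ is such an isomorphism.
\begin{enumerate}
\item The algebras $\cS_\xi$ and $\cQ_\xi=\cQ/(q-\xi)$ are Noetherian domains. The
$(q-\xi)$-adic valuations therefore extend to the two skew fields, with residue
skew fields $\Frac\cS_\xi$ and $\Frac\cQ_\xi$. A given non-zero element has
valuation zero for all but finitely many $\xi$.

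Choose generators $s_k$ of $\cS$, and write $x_i=\psi(u_i)\psi(w_i)^{-1}$ with
$u_i,w_i\in\cS$. For all but finitely many $\xi$, the elements $\psi(s_k)$ are
integral and the elements $\psi(w_i)$ are units. Then $\psi$ induces a homomorphism
$\psi_\xi:\cS_\xi\to\Frac\cQ_\xi$ whose image generates $\Frac\cQ_\xi$ as a skew
field. The same holds for $\psi^{-1}$. We fix such a $\xi$ that also satisfies the
hypothesis of (S2).

\item As $\xi$ is a root of unity, $\cQ_\xi$ is finite over its centre. This centre
is a Laurent polynomial ring in $M$ monomials $y_1,\dots,y_M$, and the analogue of
\eqref{eq:defbracket} gives $\{y_i,y_j\}_\xi\in\CC\,y_iy_j$.

The subring $\psi_\xi(Z_\xi)$ is central in $\Frac\cQ_\xi$. Over its field of
fractions, the image of $\cS_\xi$ spans a finite-dimensional domain. This is a
division algebra and hence equal to $\Frac\cQ_\xi$. It follows that
$\psi_\xi(Z_\xi)$ has transcendence degree $M$, so $M\leq N$. The same argument for
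$\psi^{-1}$ gives $N\leq M$. Consequently, $\psi_\xi$ is injective on $Z_\xi$.

\item A non-zero ideal of a domain that is finite over its centre meets the centre
non-trivially. Hence $\psi_\xi$ is injective and extends to an isomorphism
$\Frac\cS_\xi\to\Frac\cQ_\xi$. Its restriction to the centres is an isomorphism
$K\to\CC(y_1,\dots,y_N)$. It preserves the brackets \eqref{eq:defbracket}, because
these can be computed with arbitrary lifts to the valuation rings, and $\psi$ maps
lifts to lifts. By (S2), the $y_i$ are rational log-canonical coordinates for the
Goldman bracket. This contradicts Theorem \ref{thm:birational}.
\end{enumerate}
The last statement follows because a quantum cluster algebra has the same skew
field of fractions as the quantum torus of any of its seeds.
\end{proof}

\section{Outlook and conclusions}
\label{sec:outlook}

We have shown that the moduli space of flat connections on a closed surface has no
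cluster coordinates, for any semisimple group and any genus $g\geq2$, with a
reservation about contracted divisors in the borderline case. The obstruction is
the non-triviality of the gauge torsor. The Dirac bracket of the dynamical
variables forces the torsor to split at the corner of a torus chart, and its
invariants then vanish on the whole chart. This explains why the constructions of
\cite{SWZ,DS} pass to covers. For $\SL_n$, any description of the moduli space by
Laurent polynomials in $N$ variables must have degree divisible by $n$, with the
same reservation.

Three questions remain open. The first concerns Theorem \ref{thm:birational},
which we have not proved for type $A_{n-1}$ when $n$ is not a prime power, for
$C_r$ with $r\geq3$, for $D_r$ with $r\geq4$, or for $E_6$ and $E_7$. For these
groups we only have Theorem \ref{thm:charts}. An extension would require control
of the residues at those divisors at infinity where the torsor is isotropic but
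not trivial.

The second is the borderline case. Here the reducible connections have codimension
two, and a birational chart may contain a divisor that lies over them. Our results
say nothing about such charts. They are therefore consistent with the genus two
construction of \cite{CS}, and they show that it has no birational analogue in
higher genus.

Finally, we have treated only the identity component. For the twisted character
varieties of coprime rank and degree, the Brauer class is trivial and our
obstruction disappears. It would be interesting to know whether these smooth
moduli spaces contain an open torus.

\end{document}
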